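# Khintchine laws for unipotent flows, and the Laurent–Nogueira conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove sharp shrinking target theorems for one-parameter unipotent flows on $\Gamma\backslash G$. For cusp excursions we obtain the Khintchine dichotomy for every irreducible lattice and every unipotent flow. For balls around an arbitrary point we obtain the dichotomy and the optimal hitting time whenever $G$ is simple. We also prove the conjecture of Laurent and Nogueira that every dense orbit of a lattice of $SL_2(\mathbb R)$ in the plane has generic density exponent $1/2$.

## 1. Introduction

Let $G$ be a connected semisimple linear Lie group without compact factors, $K$ a maximal compact subgroup, and $\Gamma$ an irreducible lattice. Let $\mu$ be the invariant probability measure on $X=\Gamma\backslash G$, and let $u_t=\exp(tE)$ be a nontrivial unipotent subgroup. The shrinking target problem asks whether almost every orbit hits small sets as often as the Borel–Cantelli lemma allows.

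### Previous results

For diagonalizable flows, the sharp dichotomy for cusps is due to Sullivan [Su] and Kleinbock–Margulis [KM]. For unipotent flows, the weaker logarithm law for cusps was proved in special cases by Athreya–Margulis [AM], Kelmer–Mohammadi [KMo] and Yu [Yu], and in general by Kelmer–Yu [KY]. The best further results I know are these.

- **Targets invariant under $K$, in discrete time.** Kelmer [K1] and Kelmer–Yu [KY] find the hitting time exponent when $G$ has property (T) or rank one. They prove the dichotomy when matrix coefficients are summable along the flow, or when $G$ has rank one and is not locally $SL_2(\mathbb R)$. This excludes, for example, the flow $I+tE_{13}$ in $SL_3(\mathbb R)$. The dichotomy for cusps of arithmetic quotients of products of $SL_2$ is in [KMo].
- **Continuous time.** For approach to a point of a hyperbolic $n$-manifold, Kelmer [K1] places the exponent between $1/n$ and $1/(n-1)$, and predicts the latter.
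- **Balls in $X$.** For the horocycle flow, the known time to hit an $r$-ball is $r^{-3-\varepsilon}$, and is worse if $\Gamma$ has small eigenvalues [K2]. The expected time is $r^{-2}$.
- **Orbits in the plane.** For a lattice $\Gamma<SL_2(\mathbb R)$, let $\mu_\Gamma(v,w)$ be the supremum of those $\alpha$ for which $|\gamma v-w|\le\|\gamma\|^{-\alpha}$ has infinitely many solutions $\gamma\in\Gamma$. If $\Gamma v$ is dense, Laurent and Nogueira [LN1, LN2] show that $\mu_\Gamma(v,w)\le1/2$ for a.e. $w$, and that $\mu_\Gamma(v,w)\ge1/3$ when $\Gamma=SL_2(\mathbb Z)$. They conjecture in [LN2] that the generic value is $1/2$ for every such $v$, "or at least for almost every" $v$. See also [MW, GGN, K2].

### New results

Let $B_r\subset G$ be the open $r$-ball about the identity for a left-invariant Riemannian metric. Let $J$ be either the trivial group or $K$, and put
$$k=\dim G/J,\qquad D(y,r)=yJB_r .$$
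Up to a constant factor in $r$, this is the $r$-ball in $X$, or the preimage of the $r$-ball in $X/K$. Write $\operatorname{hit}(x,D)=\inf\{t\ge0:xu_t\in D\}$.

**Theorem 1 (balls).** *Suppose that $G$ is simple, or that $u_t$ projects nontrivially to a simple factor with property (T). Let $y\in X$ be arbitrary, and let $\psi:[0,\infty)\to(0,1]$ be nonincreasing.*

*(a) The set $\{t>0:xu_t\in D(y,\psi(t))\}$ is unbounded for a.e. $x$ if $\int\psi^{k-1}=\infty$, and bounded for a.e. $x$ otherwise.*

*(b) The set $\{n\in\mathbb N:xu_n\in D(y,\psi(n))\}$ is infinite for a.e. $x$ if $\sum\psi(n)^k=\infty$, and finite for a.e. $x$ otherwise.*

*(c) For some $\eta>0$ we have $\mu\{x:\operatorname{hit}(x,D(y,r))>\lambda r^{1-k}\}\ll\lambda^{-\eta}$, uniformly for small $r$ and $\lambda\ge1$. For a.e. $x$,*
$$\lim_{r\to0}\frac{\log\operatorname{hit}(x,D(y,r))}{-\log r}=k-1 .$$

With $J=K$, part (c) confirms Kelmer's prediction for unipotent flows. Theorem 1 does not cover non-simple $G$ when the flow lies entirely in factors locally isomorphic to $SO(n,1)$ or $SU(n,1)$. The next theorem has no such restriction.

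For non-uniform $\Gamma$, let $\Delta(x)$ be the distance from $xK$ to a base point of $X/K$ in the Killing metric. Then $\mu\{\Delta>R\}\asymp e^{-\kappa R}$ for some $\kappa>0$ [KM].

**Theorem 2 (cusps).** *Let $\Gamma$ be non-uniform and $R(t)\ge0$ nondecreasing. The set $\{t>0:\Delta(xu_t)>R(t)\}$ is unbounded for a.e. $x$ if $\int e^{-\kappa R(t)}dt=\infty$, and bounded for a.e. $x$ otherwise. Moreover, for some $\eta>0$, all large $R$ and all $\lambda\ge1$,*
$$\mu\{x:\operatorname{hit}(x,\{\Delta>R\})>\lambda e^{\kappa R}\}\ll\lambda^{-\eta}.$$

**Theorem 3 (the plane).** *Let $\Gamma$ be any lattice in $SL_2(\mathbb R)$.*

*(a) For every $v\in\mathbb R^2$ with dense orbit and a.e. $w$,*
$$\liminf_{\|\gamma\|\to\infty}\|\gamma\|^{1/2}|\gamma v-w|<\infty .$$
*Hence $\mu_\Gamma(v,w)=1/2$, and the Laurent–Nogueira conjecture holds in its strong form.*

*(b) Fix any $w\ne0$, and $\psi$ as in Theorem 1. The inequality $|\gamma v-w|<\psi(\|\gamma\|)$ has infinitely many solutions for a.e. $v$ if $\int\psi^2=\infty$, and for almost no $v$ otherwise. Also $\min_{\|\gamma\|\le T}|\gamma v-w|=T^{-1/2+o(1)}$ for a.e. $v$.*

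### Method

There are two main ideas. First, the second moment of the number of visits to a ball involves only the sets $B_ru_tB_r$. Because of shearing, these barely change when the ball is replaced by a much larger target (§4).

Second, averages along the flow satisfy a second-order differential equation in $\log T$. Equations of this type go back to Ratner [Ra] and Burger [Bu]. We use one to upgrade a second moment upper bound to equidistribution, and to pass from time $T^\eta$ to time $T$ with no logarithmic loss (§2).

The proof of Theorem 3(a), in §6, is a direct shearing argument and can be read independently.

Implied constants may depend on $G,\Gamma,u_t,y$ and fixed auxiliary choices. The letters $c$ and $C$ denote small and large constants.

## 2. A self-improvement principle

Complete $E$ to an $\mathfrak{sl}_2$-triple $(E,H,F)$. It integrates to a homomorphism $SL_2(\mathbb R)\to G$, and we compute in the image with $2\times2$ matrices. Put $a_s=\exp(sH/2)$ and $\bar u_z=\exp(zF)$, so that $a_su_ta_{-s}=u_{e^st}$.

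Let $\pi(g)f(x)=f(xg)$ on $L^2(X)$, and $f^\circ=f-\int f$. Let $\varphi_r$ be a smooth probability density supported in $B_r$, with first derivatives of $L^1$-norm $O(1/r)$. Fix a smooth probability density $\chi$ supported in $(1/2,1)$, and set
$$A_T=\int\chi(t)\pi(u_{tT})\,dt,\qquad A_T'=\int\chi'(t)\pi(u_{tT})\,dt,\qquad \bar A_T=\int_0^1\pi(u_{tT})\,dt,$$
$$c_f(t)=\langle\pi(u_t)f,f\rangle,\qquad I_T(f)=\frac1T\int_{-T}^T|c_f(t)|\,dt .$$

Always $\|A_Tf\|^2\ll I_T(f)$. For $f\ge0$, expanding squares gives $I_{cT}(f)\ll\|A_Tf\|^2\ll\|\bar A_Tf\|^2\le I_T(f)$. Cutting $[0,L]$ into intervals gives $\|\bar A_Lf\|\le2\|\bar A_Tf\|$ for $L\ge T$. Hence
$$\|A_Tf\|^2\asymp\|\bar A_Tf\|^2\asymp I_T(f),\qquad I_L(f)\ll I_T(f)\qquad(f\ge0,\ L\ge T).\tag{2.1}$$

Put $V_f(\tau)=e^{\tau/2}\|A_{e^\tau}f\|$. Say that $f$ *has exponent* $\theta$ if $V_f(\tau)=O_{f,\varepsilon}(e^{(\theta+\varepsilon)\tau})$ as $\tau\to\infty$, for every $\varepsilon>0$. No uniformity in $f$ is required. We use two standard facts.

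**(S1)** If $G$ is simple, or if $G$ is adjoint and $\Gamma$ is non-uniform, there is $\theta<1/2$ such that all smooth vectors in $L_0^2(X)$ have exponent $\theta$. This follows from polynomial mixing [KM, Theorem 1.12 and §3].

**(S2)** Let $G_1$ be a simple factor to which $u_t$ projects nontrivially. Consider a unitary representation of $G$ whose irreducible $G_1$-constituents have $K$-finite matrix coefficients $O(\|\operatorname{Ad}g\|^{-1/2+\varepsilon})$. Then its smooth vectors have exponent $0$.

Indeed, the restriction to the projection of $SL_2(\mathbb R)$ in $G_1$ is tempered, so $c_f(t)=O(|t|^{-1+\varepsilon})$ [CHH]. The other factors of $G$ preserve Sobolev norms along $G_1$ and so do not affect this bound. If $G_1$ has property (T), the hypothesis holds for $L^2_0(X)$, by [Oh] in higher rank and [BB] in rank one.

**Lemma 2.1.** *Let $f$ be a smooth vector of exponent $\theta\in[0,1/2)$. Suppose that $\|A_T'Ff\|\le\beta$ for all $T\ge e^{\tau_0}$. Then for all $h>0$ and all integers $j\ge1$,*
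$$V_f(\tau_0+jh)\ll_\theta je^{\theta jh}\big(V_f(\tau_0)+V_f(\tau_0+h)+\beta e^{-\tau_0/2}\big).$$

*Proof.* Let $v(\tau)=e^{\tau/2}A_1\pi(a_{-\tau})f$, so that $\|v(\tau)\|=V_f(\tau)$. The Casimir operator $\Lambda=\frac14(H-1)^2+EF$ commutes with $SL_2(\mathbb R)$ and is essentially self-adjoint. Since $F\pi(a_{-\tau})=e^{-\tau}\pi(a_{-\tau})F$ and $A_1E=-A_1'$, we have
$$v''-\Lambda v=\xi,\qquad\text{where }\xi(\tau)=e^{-\tau/2}A_1'\pi(a_{-\tau})Ff .$$
Here $\|\xi(\tau)\|\le\beta e^{-\tau/2}$ for $\tau\ge\tau_0$. Apply a spectral projection of $\Lambda$ to this equation. It suffices to prove the bound uniformly on compact spectral intervals of the following two kinds.

*Case $\Lambda\le\theta^2$.* Put $S(\sigma)=\sinh(\sigma\sqrt\Lambda)/\sqrt\Lambda$, which has norm at most $\sigma e^{\theta\sigma}$. Then
$$p(\tau)=\int_0^\infty S(\sigma)\xi(\tau+\sigma)\,d\sigma$$
solves the same equation as $v$, and $\|p(\tau)\|\ll_\theta\beta e^{-\tau/2}$. The difference $z=v-p$ solves $z''=\Lambda z$. Therefore
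$$z(\tau_0+jh)=U_jz(\tau_0+h)-U_{j-1}z(\tau_0),\qquad U_j=\sum_{i=0}^{j-1}e^{(j-1-2i)h\sqrt\Lambda}.$$
The bound follows from $\|U_j\|\le je^{\theta jh}$.

*Case $\Lambda\ge\theta_1^2$, with $\theta_1>\theta$.* The function $q=v'+\sqrt\Lambda\,v$ satisfies $q'-\sqrt\Lambda\,q=\xi$. It is $O(e^{(\theta+\varepsilon)\tau})$, because $v$ and $v''$ are. Hence
$$q(\tau)=-\int_0^\infty e^{-\sigma\sqrt\Lambda}\xi(\tau+\sigma)\,d\sigma,\qquad\|q(\tau)\|\le2\beta e^{-\tau/2}.$$
Solving $v'+\sqrt\Lambda\,v=q$ gives $\|v(\tau)\|\le\|v(\tau_0)\|+4\beta e^{-\tau_0/2}$ for $\tau\ge\tau_0$. ∎

Taking $e^{\tau_0}=1/r$ and $h\le1$, we see that a smooth vector of exponent $0$ satisfies
$$\|A_Tf\|\ll(rT)^{-1/2}\log(2T)\,(\|f\|+r\|Ff\|)\qquad(T\ge1/r\ge1).\tag{2.2}$$

**Proposition 2.2.** *Assume that all smooth vectors in $L^2_0(X)$ have exponent $\theta<1/2$. Let $(\mathcal D_T)_{T>0}$ be a decreasing family of open sets. Suppose that for all large $T$ there are measurable sets $S_T$ such that, with $S_T^+=S_TB_{c/T}$,*
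$$\mu(S_T)\gg T^{-1},\qquad S_T^+\subset\mathcal D_Tu_{[-1,1]},\qquad I_T(1_{S_T^+})\ll T^{-2}.\tag{2.3}$$
*Then:*

*(i) For some $\eta>0$, $\mu\{x:\operatorname{hit}(x,\mathcal D_T)>\lambda T\}\ll\lambda^{-\eta}$ for large $T$ and $\lambda\ge1$.*

*(ii) If $\Psi$ is nondecreasing and $\int^\infty dt/\Psi(t)=\infty$, then $\{t>0:xu_t\in\mathcal D_{\Psi(t)}\}$ is unbounded for a.e. $x$.*

*Proof.* Let $f_T=\pi(\varphi_{c/T})1_{S_T}$. Then $0\le f_T\le1_{S_T^+}$, $|Ff_T|\ll T1_{S_T^+}$ and $\int f_T\asymp1/T$. By (2.1), for $L\ge T$ we have $\|A_Lf_T^\circ\|\ll1/T$ and $\|A_L'Ff_T\|\ll1$.

Apply Lemma 2.1 with $e^{\tau_0}=T$ and $h\le1$. For a fixed $\eta\in(0,\frac12-\theta)$, this gives the second case of
$$\|A_Lf_T^\circ\|\ll\begin{cases}(LT)^{-1/2},&L\le T,\\ T^{-1}(T/L)^\eta,&L\ge T.\end{cases}\tag{2.4}$$
The first case follows from $I_L\le(T/L)I_T$. If $\operatorname{hit}(x,\mathcal D_T)>2\lambda T$, then $A_{\lambda T}f_T(x)=0$. Chebyshev's inequality proves (i).

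For (ii), put $T_j=\max(2^j,\Psi(2^{j+2}))$ and $p_j=2^j/T_j\le1$. Then $\sum p_j=\infty$. For large $j$ let
$$Y_j=2^jA_{2^j}^2f_{T_j}.$$
This is a bounded nonnegative function with mean $\asymp p_j$. The $A_L$ are commuting normal contractions. Hence, for $i\le j$, (2.4) gives
$$|\operatorname{Cov}(Y_i,Y_j)|\le2^i\|A_{2^j}f_{T_i}^\circ\|\cdot2^j\|A_{2^j}f_{T_j}^\circ\|\ll2^{-\eta(j-i)}\sqrt{p_ip_j}.$$
So $\operatorname{Var}\sum_{j\le n}Y_j\ll\sum_{j\le n}p_j$, and $\sum Y_j=\infty$ almost everywhere. Whenever $Y_j(x)>0$, there is $t\in[2^j-1,2^{j+1}+1]$ with $xu_t\in\mathcal D_{T_j}\subset\mathcal D_{\Psi(t)}$. ∎

## 3. Reduction of Theorem 1 to a second moment bound

The following estimate is proved in §4.

**Proposition 3.1.** *Under the hypotheses of Theorem 1, for small $r$ there is a point $y_r$ such that $D_r=D(y_r,r)$ satisfies*
$$\int_{|t|\le r^{1-k}}\mu(D_r\cap D_ru_t)\,dt\ll r^{k+1}.$$
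*Here $y_r=y$, except that when $G$ is locally $SL_2(\mathbb R)$ and $J$ is trivial we take $y_r\in yB_{O(r)}$.*

By (2.1), this implies
$$\|\bar A_L1_{D_r}\|\ll r^k\qquad(L\ge r^{1-k}).\tag{3.1}$$
We also use an elementary transversality bound. For $Z$ in a compact subset of $\mathfrak g\setminus\operatorname{Lie}J$, and uniformly in $x$,
$$|\{z\in[0,L]:x\exp(zZ)\in D_r\}|\ll r(1+L).\tag{3.2}$$
Indeed, a short segment of this curve meets boundedly many local sheets of $D_r$ and crosses each in time $O(r)$.

*Proof of Theorem 1(a) and (c).* Let $T=r^{1-k}$ and $S_T=D(y_r,cr)u_{[0,1]}$. By (3.2), $\mu(S_T)\gg r^{k-1}$. Since $1/T\le r$, for small $c$ we have $S_T^+\subset D(y_r,r/2)u_{[0,1]}$. Therefore
$$1_{S_T^+}\ll r^{-1}\int_{-2}^2\pi(u_t)1_{D_r}\,dt .$$
By (3.1), condition (2.3) holds with $\mathcal D_T=D(y,CT^{-1/(k-1)})$. Proposition 2.2 gives the divergence case of (a) and the tail bound in (c).

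In the other direction, $\mu(D(y,r)u_{[-1,0]})\ll r^{k-1}$. This gives the convergence case of (a), and also $\mu\{\operatorname{hit}(\cdot,D(y,r))\le L\}\ll(1+L)r^{k-1}$. The limit in (c) follows from the two hitting time bounds, by Borel–Cantelli along $r=2^{-j}$ and monotonicity. ∎

*Proof of Theorem 1(b).* Only the divergence case needs proof. We start with two estimates. First,
$$\mu(D_r\cap D_ru_n)\ll r^k(n^{-2}+r)\qquad(n\ne0).\tag{3.3}$$
By invariance, the left side equals $r^{-1}\int_X\int_0^r1_{D_r}(x\bar u_z)1_{D_r}(x\bar u_zu_n)\,dz\,d\mu$. Only a set of $x$ of measure $O(r^k)$ contributes. Also $x\bar u_zu_n=xu_n\exp(zn^2Z_n)$, where $Z_n=n^{-2}\operatorname{Ad}(u_{-n})F\to-E$. So (3.2) gives (3.3) for large $|n|$. For bounded $n$ it is trivial.

Second, write $D_r^-=D(y_r,r/2)$. If $r\le r'$, $|n|\ge1/(2r)$ and $|t-n|\le c$, then
$$\mu(D_{r'}^-\cap D_r^-u_n)\le\mu(D_{r'}\cap D_ru_t).\tag{3.4}$$
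To see this, translate by $a_s$, where $e^s=n/t$. We have $u_na_s=a_su_t$ and $s=O(cr)$.

Now let $r_j=c\min(\psi(2^{j+1}),2^{-j/k})$ and $p_j=2^jr_j^k$, so that $\sum p_j=\infty$. Discard those $j$ with $2^j<r_j^{1-k}$. For these $p_j<r_j$, so their total contribution is finite. Then keep only large $j$ of one parity, chosen so that the sum still diverges. Put
$$N_j(x)=\sum_{2^j\le n<2^{j+1}}1_{D_{r_j}^-}(xu_n),\qquad\int N_j\asymp p_j .$$

Let $i\le j$. By (3.4) and (3.1), pairs of times at distance at least $1/(2r_j)$ contribute to $\int N_iN_j$ at most a constant times
$$2^i\int_{|t|\le2^{j+2}}\mu(D_{r_i}\cap D_{r_j}u_t)\,dt\ll2^{i+j}\|\bar A_{2^{j+3}}1_{D_{r_i}}\|\,\|\bar A_{2^{j+3}}1_{D_{r_j}}\|\ll p_ip_j .$$
Closer pairs occur only when $i=j$, and by (3.3) they contribute $O(p_j)$.

By the Paley–Zygmund inequality, $\sum N_j=\infty$ on a set of positive measure. So the set of $x$ with infinitely many hits has positive measure. As $\psi$ is nonincreasing, $u_1$ maps this set into itself. By Moore's ergodicity theorem it has full measure. ∎

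## 4. Proof of Proposition 3.1

By (3.2), bounded times contribute $O(r^{k+1})$. By symmetry we consider only $t\ge1$.

### 4.1 Enlarging the target

In §4.1 and §4.2, assume that $G$ is not locally $SL_2(\mathbb R)$. Let $N$ be the connected group whose Lie algebra is the sum of the positive eigenspaces of $\operatorname{ad}H$. Under our hypotheses the span of $E,H,F$ is not an ideal, so $\dim N\ge2$.

For a probability measure $\nu$ on $G$ with bounded, compactly supported density, let $\nu^y$ be the density of its image under $g\mapsto yg$. Write $\check\nu$ for its image under inversion. Unfolding gives
$$c_{\nu^y}(t)=\sum_{\gamma\in\operatorname{Stab}(y)}(\nu*\delta_{u_t}*\check\nu)(\gamma).\tag{4.1}$$
The densities on the right are continuous. So an inequality between such measures gives the same inequality between correlations.

Let $\beta_r$ be normalized Haar measure on $B_r$, let $m_J$ be Haar probability on $J$, and put $\nu_r=m_J*\beta_r$. Then $\nu_r$ has density $O(r^{-k})$, and $1_{D_r}\ll r^k\nu_{2r}^y$.

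For $cr\le\epsilon\le c$, let $\omega_\epsilon$ be the law of $p=na_su_z$. Here $\log n$ is uniform in the $\epsilon$-ball of $\operatorname{Lie}N$, $s$ is uniform in $[-\epsilon,\epsilon]$, and $z$ is uniform in $[-c,c]$, independently. The enlarged target is
$$f_\epsilon=(\nu_{Cr}*\omega_\epsilon*\varphi_r)^y .$$

**Lemma 4.1.** *We have $\int f_\epsilon=1$ and $\|f_\epsilon\|^2+r^2\|Zf_\epsilon\|^2\ll r^{3-k}\epsilon^{-2}$ for bounded $Z\in\mathfrak g$. If $L\ge1$ and $\epsilon=c\min(1,rL)$, then*
$$\int_L^{2L}\mu(D_r\cap D_ru_t)\,dt\ll r^{2k}\int_{L/2}^{3L}c_{f_\epsilon}(t)\,dt.\tag{4.2}$$

*Proof.* The algebra $\mathbb RH+\operatorname{Lie}N$ meets $\operatorname{Lie}J$ trivially, since its elements have real adjoint eigenvalues. So for fixed $g$, the condition $gp^{-1}\in JB_{Cr}$ confines $p$ to a ball of radius $O(r)$. This constrains in turn $s$, the coset $nu_{\mathbb R}$, and $z$. Its probability is therefore
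$$\ll(r/\epsilon)\,(r/\epsilon)^{\dim N-1}\,r\ll r^3\epsilon^{-2}.$$
Thus $(\nu_{Cr}*\omega_\epsilon)^y$ is a probability density bounded by $O(r^{3-k}\epsilon^{-2})$. The norm bounds follow.

Now let $t\in[L,2L]$, so that $\epsilon/t\le cr$. Take $p_i=n_ia_{s_i}u_{z_i}$ in the support of $\omega_\epsilon$, for $i=1,2$. Put $t'=e^{-(s_1+s_2)/2}t-z_1+z_2\in[L/2,3L]$. We claim that
$$u_t\in B_{O(r)}\,p_1u_{t'}p_2^{-1}\,B_{O(r)}.\tag{4.3}$$
Matrix multiplication gives
$$p_1u_{t'}p_2^{-1}=n_1\bar u_{x_-}u_t\bar u_{x_+}n_2^{-1},\qquad x_\pm=\frac{e^{\pm(s_1-s_2)/2}-1}{t}=O(r).$$
To absorb $n_1$ and $n_2$, use the identity
$$u_t=\bar u_{1/t}\,w_t\,\bar u_{1/t},\qquad w_t=\begin{pmatrix}0&t\\-1/t&0\end{pmatrix}=a_{2\log t}w_1.\tag{4.4}$$
If $n\in N$ has size $O(\epsilon)$, its commutator with $\bar u_{1/t}$ has size $O(\epsilon/t)$. So do $w_t^{-1}nw_t$ and $w_tnw_t^{-1}$, since the eigenvalues of $\operatorname{ad}H$ on $\operatorname{Lie}N$ are at least $1$. Hence $nu_t$ and $u_tn$ lie in $B_{O(r)}u_tB_{O(r)}$. This proves (4.3).

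For $b\in B_{O(r)}$, bounded $p$, and $C$ large enough, we have $\nu_{2r}*\delta_{bp}\ll\nu_{Cr}*\delta_p*\varphi_r$. Writing $\sigma_p$ for the last measure, (4.3) gives
$$\nu_{2r}*\delta_{u_t}*\check\nu_{2r}\ll\sigma_{p_1}*\delta_{u_{t'}}*\check\sigma_{p_2}.$$
Integrate in $t$, using $dt'\asymp dt$. Then average over $p_1,p_2$ and apply (4.1). ∎

For $L\le1/r$, the trivial bound $c_{f_\epsilon}\le\|f_\epsilon\|^2$ makes (4.2) $O(r^{k+1}/L)$. Summed over dyadic $L$, this is $O(r^{k+1})$.

For $L\ge1/r$, the function $f_\epsilon$ does not depend on $L$. Call it $f$. By (2.1) it remains to prove
$$\|A_Tf\|\ll1,\qquad T=r^{1-k}.\tag{4.5}$$

### 4.2 Property (T)

If $u_t$ projects nontrivially to a factor with property (T), then $f-1$ has exponent $0$ by (S2). By (2.2) and Lemma 4.1,
$$\|A_T(f-1)\|^2\ll(rT)^{-1}r^{3-k}\log^2(1/r)=r\log^2(1/r).\tag{4.6}$$
This proves (4.5). It remains to treat simple groups of rank one.

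### 4.3 Counting in rank one

Let $\alpha$ be the indivisible positive root of $\mathbb RH$, so that $\alpha(H)\in\{1,2\}$. Let $m_1,m_2$ be the multiplicities of $\alpha,2\alpha$. Put $2\rho=m_1+2m_2$ and $\hat a_\ell=\exp(\ell H/\alpha(H))$.

Let $o=K\in G/K$, and scale the metric so that $d(o,\hat a_\ell o)=|\ell|+O(1)$. Spheres of radius $\ell\gg1$ then have area $\asymp e^{2\rho\ell}$. By (4.4),
$$\ell(t):=d(o,u_to)=\alpha(H)\log t+O(1)\qquad(t\ge1).$$
Since $K$ is transitive on spheres about $o$, for $z,z'\in G/K$ and bounded $\delta$ we have
$$\operatorname{vol}\{g:d(go,z)\le\delta,\ d(gu_to,z')\le\delta\}\ll\delta^{2\dim(G/K)-1}e^{-2\rho\ell(t)}.\tag{4.7}$$

Fix a $\Gamma$-invariant family of disjoint open horoballs, missing $o$, whose complement is compact modulo $\Gamma$ [GR]. The family is empty if $\Gamma$ is uniform. Given $z_1,z_2\in G/K$, call $\gamma\in\Gamma$ *exceptional* if $z_1$ and $\gamma z_2$ lie in the same horoball.

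**Lemma 4.2.** *Let $L\ge0$ and $h_i=d(z_i,\Gamma o)$. Among the $\gamma$ with $d(z_1,\gamma z_2)\le L$, there are $O(e^{2\rho L})$ nonexceptional and $O(e^{\rho(L+h_1+h_2)})$ exceptional elements, uniformly in $z_1,z_2$.*

*Proof.* By packing, any ball of radius $L$ contains $O(e^{2\rho L})$ points of $\Gamma o$. This settles the case in which $z_1$ lies in no horoball.

Suppose $z_1$ lies in the horoball $\mathcal H$. For nonexceptional $\gamma$, the segment $[z_1,\gamma z_2]$ crosses $\partial\mathcal H$, at bounded distance from a point $o'\in\Gamma o$. Given $o'$, packing about $z_2$ leaves $O(e^{2\rho(L-d(z_1,o'))})$ choices of $\gamma$. Moreover
$$\sum_{o'}e^{-2\rho d(z_1,o')}\ll\int_{d(z,\partial\mathcal H)\le C}e^{-2\rho d(z_1,z)}\,dz\ll1.$$
The last bound follows in polar coordinates about $z_1$, since in curvature $\le-1$ a geodesic spends bounded total time within distance $C$ of a horosphere.

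For exceptional $\gamma$, the segment reaches depth at most $h=(L+h_1+h_2)/2$ in $\mathcal H$. So its endpoints project to points at bounded distance on the horosphere of depth $h$. The projections of the points $\gamma z_2$ to $\partial\mathcal H$ therefore lie in a horospherical ball of volume $O(e^{2\rho h})$. They belong to one orbit of $\operatorname{Stab}_\Gamma(\mathcal H)$, which acts properly and cocompactly on $\partial\mathcal H$. This gives the second bound. ∎

**The case $J=K$.** The squared Hilbert–Schmidt norm of $\operatorname{Ad}u_t$ is a polynomial in $t$. It equals $2m_1\cosh2\ell(t)+2m_2\cosh4\ell(t)$ plus a constant. Hence $\ell'(t)\asymp1/t$ for large $t$.

Let $z$ be a lift of $yK$, and unfold $\int_L^{2L}\mu(D_r\cap D_ru_t)\,dt$ as a sum over $\Gamma$. There are $O(e^{2\rho\ell(L)})$ nonzero terms. Each requires $\ell(t)=d(z,\gamma z)+O(r)$, which confines $t$ to a set of measure $O(rL)$. By (4.7) the integral is $O(Lr^{2k})$. Summing over dyadic $L\le r^{1-k}$ proves the proposition in this case.

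### 4.4 Rank one, $J$ trivial, $G$ not locally $SL_2(\mathbb R)$

Here $k=\dim G$ and $\rho\ge1$. Let $M$ be the maximal compact subgroup of the centralizer of $H$, and write $\phi_M=\int_M\pi(m)\phi\,dm$.

**Lemma 4.3.** *A smooth vector $\phi\in L^2(X)$ with $\phi_M=0$ has exponent $0$.*

*Proof.* We use the classification of the unitary dual [Hi, Kr, BB]. A nontempered irreducible unitary representation is a Langlands quotient with parameters $\sigma\in\widehat M$ and $0<\lambda\le\rho$. Its $K$-finite coefficients are $O(e^{(\lambda-\rho+\varepsilon)d(o,go)})$. If $\sigma$ is nontrivial, then $\lambda\le\rho-1$.

The Laplace spectrum of $X/K$ below $\rho^2$ is finite, with finite multiplicities. Also $\|\operatorname{Ad}g\|\ll e^{2d(o,go)}$. So $L^2_0(X)$ is the sum of a representation covered by (S2) and finitely many spherical complementary series with $\zeta=\rho-\lambda\in(0,1)$. We may assume that $\phi$ lies in one of the latter.

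Realize its smooth vectors as functions on $N$, and let $|n|$ be a homogeneous norm. In this model
$$\langle\pi(\hat a_\ell)\phi_1,\phi_2\rangle=e^{-\zeta\ell}\int_N\phi_1(\hat a_{-\ell}n\hat a_\ell)\,\overline{\mathcal J\phi_2(n)}\,dn .$$
Here $\mathcal J$ is the standard intertwining operator, $\phi_1$ is bounded, and $|\mathcal J\phi_2(n)|\ll(1+|n|)^{2\zeta-4\rho}$.

If $(\phi_1)_M=0$, then $\phi_1$ vanishes at the identity of $N$, which is fixed by $M$. Thus $|\phi_1(n)|\ll|n|^{1-\zeta}$, and the coefficient is
$$\ll e^{-\ell}\int_N|n|^{1-\zeta}(1+|n|)^{2\zeta-4\rho}\,dn\ll e^{-\ell}.$$
The integral converges because $N$ has homogeneous dimension $2\rho>1+\zeta$.

Since $w_1$ normalizes $M$, we may take $\phi_1=\pi(w_1)\phi$. By (4.4), $c_\phi(t)=\langle\pi(w_t)\phi,\phi\rangle+O(1/t)=O(1/t)$. ∎

As in (4.6), it follows that $\|A_T(f-f_M)\|\ll1$. To prove (4.5) we now show that $I_T(f_M)\ll1$.

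Let $s=\log(1/r)$. Fix a compact symmetric identity neighbourhood $\bar N_1$ in the group opposite to $N$, and put $\bar N_r=\hat a_s\bar N_1\hat a_{-s}$. This set lies in $B_{O(r)}$ and has Haar measure $\asymp r^{2\rho}$. If $\vartheta$ is its normalized Haar measure, then $\beta_{Cr}\ll\beta_{C'r}*\vartheta$.

The measure $\omega_c*m_M$ has bounded density on a compact subset $P_0$ of the parabolic subgroup $M\hat a_{\mathbb R}N$. Absorbing $\varphi_r$ into $\beta_{Cr}$, we obtain
$$f_M\ll r^{-2\rho}\int1_{yb\bar N_rP_0}\,d\beta_{C'r}(b).\tag{4.8}$$
In particular $c_{f_M}\ll r^{-2\rho}$.

Let $t\ge r^{-2}$, and let $g_1,g_2\in G$ be bounded. Then
$$\mu(\Gamma g_1\bar N_rP_0u_t\cap\Gamma g_2\bar N_rP_0)\le\sum_{\gamma\in\Gamma}\operatorname{vol}(g_1\bar N_rP_0u_t\cap\gamma g_2\bar N_rP_0).$$
By (4.7), each term is $O(e^{-2\rho\ell(t)})$. A nonzero term requires $g_1^{-1}\gamma g_2\in\bar N_rP_0u_tP_0^{-1}\bar N_r$.

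Conjugation by $\hat a_{-s}$ keeps $\bar N_r$ and $P_0$ bounded. It takes $u_t$ to $u_{t'}$, with $t'=tr^{2/\alpha(H)}\ge1$. So the points $z_i=g_i\hat a_so$ satisfy
$$d(z_1,\gamma z_2)\le\ell(t)-2s+O(1),\qquad d(z_i,\Gamma o)\le s+O(1).$$
By Lemma 4.2 there are $O(r^{4\rho}e^{2\rho\ell(t)}+e^{\rho\ell(t)})$ nonzero terms. With (4.8), this gives $c_{f_M}(t)\ll1+r^{-4\rho}t^{-\rho}$ for $t\ge r^{-2}$. Consequently
$$\int_0^Tc_{f_M}(t)\,dt\ll T+r^{-2\rho-2}\log(1/r).$$
Finally, $k-1=2\rho+m_1+\dim M\ge2\rho+3$. So the right side is $O(T)$, as required.

### 4.5 The horocycle flow, $J$ trivial

We may assume $G=SL_2(\mathbb R)$. After conjugating $\Gamma$, we may assume that $y$ is the identity coset. Under $g\mapsto ge_1$, Haar measure is area measure on $\mathbb R^2\setminus\{0\}$ times $dt$ on the fibres.

Let $z=i/r$ in the upper half-plane. If $z$ lies in one of our horoballs, the elements of its stabilizer act by
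$$p\mapsto\pm\big(p+j\xi\det(v_0,p)\,v_0\big),\qquad j\in\mathbb Z.\tag{4.9}$$
Here $|v_0|=1$, and $\xi\gg1$ by discreteness of $\Gamma$. Choose $g_r\in B_{O(r)}$ so that $\Sigma=g_rB_re_1$ has distance at least $r$ from $\mathbb Rv_0$. If $z$ lies in no horoball, take $g_r=1$. Put $y_r=\Gamma g_r$.

The set $\Sigma$ has diameter $O(r)$, and the fibres of $g_rB_r\to\Sigma$ have length $O(r)$. Unfolding therefore gives
$$\int_{|t|\le r^{-2}}\mu(D_r\cap D_ru_t)\,dt\ll r^2\sum_\gamma\operatorname{area}(\Sigma\cap\gamma^{-1}\Sigma),$$
where $\gamma\in B_{O(r)}u_tB_{O(r)}$ for some $|t|\le r^{-2}$. We must show that the sum is $O(r^2)$.

Apply Lemma 4.2 with $z_1=z_2=z$. The exceptional elements have the form (4.9). By the choice of $g_r$, each $p\in\Sigma$ is mapped into $\Sigma$ by only $O(1)$ of them. So they contribute $O(r^2)$.

For the other elements, note that
$$1+|\gamma_{12}|\asymp1+|t|,\qquad\gamma_{11},\gamma_{22}=O(1+r|t|),\qquad\gamma_{21}=O(r+r^2|t|).$$
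Conjugating by $\operatorname{diag}(r^{1/2},r^{-1/2})$ shows that $d(z,\gamma z)\le2\log(1+r|t|)+O(1)$. Here $\rho=1/2$, so $O(1+r^2L^2)$ nonexceptional elements have $1+|\gamma_{12}|\asymp L$.

For each of them, the first coordinate of the condition $\gamma p\in\Sigma$ shows that $\operatorname{area}(\Sigma\cap\gamma^{-1}\Sigma)\ll r^2/L$. The sum of $r^2(1+r^2L^2)/L$ over dyadic $1\le L\ll r^{-2}$ is $O(r^2)$.

This completes the proofs of Proposition 3.1 and Theorem 1. ∎

## 5. Proof of Theorem 2

We may assume that $G$ is adjoint. The convergence case is Borel–Cantelli, since $\Delta(xu_t)$ changes by $O(1)$ in unit time. For the remaining assertions we verify (2.3) with $\mathcal D_T=\{\Delta>\kappa^{-1}\log T-C\}$.

### 5.1 Reduction theory

If $G$ has real rank at least two, Margulis' theorem makes $\Gamma$ an arithmetic subgroup of a $\mathbb Q$-simple group. Say that $\Gamma$ is of *type I* if $G$ has real rank one or the $\mathbb Q$-rank is one, and of *type II* otherwise. In type II every simple factor has real rank at least two, so (S2) applies.

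We choose a parabolic subgroup $P$ and a unit-speed one-parameter group $b_s$ in its split component. In real rank one, $P$ is the stabilizer of a cusp. Otherwise, $b_s$ runs along an edge of the rational Weyl chamber on which the sum of the positive roots grows most slowly, and $P$ is the corresponding maximal rational parabolic.

Let $\mathfrak n$ be the Lie algebra of the unipotent radical of $P$. Let $v_P\in\bigwedge^{\dim\mathfrak n}\mathfrak g$ represent $\mathfrak n$, with norm one for a $K$-invariant norm. The computation of the tail of $\Delta$ on Siegel sets [KM, §5] says that $b_sv_P=e^{\kappa s}v_P$.

Let $Q$ be the stabilizer of $\pm v_P$. Then $\Gamma_P=\Gamma\cap P$ is a lattice in $Q$. The cone $\mathcal C=Gv_P/\pm$ has an invariant measure $|\cdot|$, which satisfies $|\lambda D|=\lambda|D|$ for $\lambda>0$. For $x=\Gamma g$ and $D\subset\mathcal C$, put
$$\mathcal L_x=g^{-1}\Gamma v_P\subset\mathcal C,\qquad\Theta_D(x)=\#(\mathcal L_x\cap D).$$
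This is the incomplete Eisenstein series used in [KMo, Yu]. By unfolding, $\int\Theta_D$ is a constant times $|D|$.

We need three facts from reduction theory [Bo, GR].

**(R1)** If $\mathcal L_x$ contains a vector of norm at most $1/T$, then $\Delta(x)\ge\kappa^{-1}\log T-O(1)$.

Indeed, $\kappa^{-1}\log\|g^{-1}v_P\|$ is a Busemann function on $G/K$, hence $1$-Lipschitz, and $\Gamma v_P$ is bounded away from $0$.

**(R2)** In type I, there is $c_0>0$ such that each $\mathcal L_x$ contains at most one vector of norm less than $c_0$. Distinct vectors of $\mathcal L_x$ correspond to opposite parabolic subgroups.

These are the disjointness of horoballs and the Bruhat decomposition.

**(R3)** For compact $\Omega\subset Q$ there is $\delta>0$ such that the following holds for large $s$. If $\gamma qb_s=q'b_sg$, with $\gamma\in\Gamma$, $q,q'\in\Omega$ and $\|\operatorname{Ad}g\|\le e^{\delta s}$, then $\gamma\in P$.

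In type I this follows from (R2). In type II, fix a $\Gamma$-invariant lattice $\mathfrak g_{\mathbb Z}\subset\mathfrak g_{\mathbb Q}$, and let $Z$ run over a basis of $\mathfrak g_{\mathbb Z}\cap\mathfrak n$. For small $\delta$,
$$\operatorname{Ad}(q'b_s)^{-1}\operatorname{Ad}(\gamma)Z=\operatorname{Ad}(g)\operatorname{Ad}(qb_s)^{-1}Z\longrightarrow0\qquad(s\to\infty).$$
But $\operatorname{Ad}b_{-s}$ does not contract $\mathfrak g/\mathfrak n$, in which $\mathfrak g_{\mathbb Z}$ has discrete image. So $\operatorname{Ad}(\gamma)Z\in\mathfrak n$, and $\gamma\in P$.

### 5.2 The targets

There is a nonempty bounded open set $\mathcal O\subset G$ with
$$P\mathcal Ou_t\cap P\mathcal O=\varnothing\qquad(|t|\ge1).\tag{5.1}$$
To construct it, note that $P$ contains no nontrivial connected normal subgroup of $G$. So $E$ acts nontrivially, and nilpotently, on the span of $Gv_P$. Choose linear forms $l_1$ and $l_0=l_1\circ E\ne0$ on this span with $l_0\circ E=0$. The function
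$$\phi(g)=-\frac{l_1(g^{-1}v_P)}{l_0(g^{-1}v_P)}$$
is left $P$-invariant and satisfies $\phi(gu_t)=\phi(g)+t$. Take $\mathcal O$ on which $|\phi|<1/2$.

Choose a nonempty open $\mathcal O'$ with $\mathcal O'B_{3c}\subset\mathcal O$, and a compact identity neighbourhood $\Omega\subset Q$. For $T=e^{\kappa s}$, put
$$S_T=\Gamma\Omega b_s\mathcal O',\qquad\tilde S_T=\Gamma\Omega b_s\mathcal O,\qquad W_T=T^{-1}\mathcal O^{-1}v_P\subset\mathcal C .$$
Then $1_{\tilde S_T}\le\Theta_{W_T}$. Hence $\mu(\tilde S_T)\ll1/T$, and $\tilde S_T\subset\mathcal D_T$ by (R1).

By (R3), for large $T$ the set $\Gamma_P\backslash\Gamma_P\Omega b_s\mathcal O'$ injects into $X$. So $\mu(S_T)\gg1/T$. It remains to prove that $I_T(1_{S_T^+})\ll T^{-2}$.

### 5.3 Type II

Let $f=\pi(\varphi_c)1_{S_TB_{2c}}$. Then $1_{S_T^+}\le f\le1_{\tilde S_T}$ and $\|f\|+\|Ff\|\ll T^{-1/2}$.

Since $\operatorname{Ad}u_t$ grows polynomially, (R3) and (5.1) give a fixed integer $j$ such that $c_f(t)=0$ for $1\le|t|\le T^{1/j}$. Hence
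$$V_{f^\circ}(\tau)\ll T^{-1/2}\qquad(0\le\tau\le j^{-1}\log T).$$
Apply Lemma 2.1 with $\theta=0$, $\tau_0=0$ and $h=j^{-1}\log T$. As $j$ is fixed, we get $\|A_Tf^\circ\|\ll1/T$. Since also $\int f\ll1/T$, (2.1) gives $I_T(f)\ll T^{-2}$.

### 5.4 Type I

Define a $G$-invariant measure $\mathfrak m$ on $\mathcal C^2$ by
$$\mathfrak m(D\times D')=\int_X\#\{(v,v')\in\mathcal L_x^2\cap(D\times D'):v\ne v'\}\,d\mu(x).$$
Any compact $D$ is covered by finitely many $G$-translates of $\{\|v\|<c_0\}$. So (R2) gives $\Theta_{gD}\ll_D1$, uniformly in $g\in G$.

The next lemma is a version of Sullivan's disjoint spheres argument [Su].

**Lemma 5.1.** *For open $D,D'\subset\mathcal C$, we have $\mathfrak m(D\times D')\ll|[1,2]D|\cdot|D'|$.*

*Proof.* Let $\langle\cdot,\cdot\rangle$ be the invariant bilinear form induced by the Killing form. By (R2), $\mathfrak m$ is carried by the set of opposite pairs, which is conull for the product measure. On that set $|\langle v,v'\rangle|>0$, and the level sets of this function are single $G$-orbits. This is because $G$ is transitive on pairs of opposite conjugates of $P$, and their common Levi subgroup scales the two vectors inversely.

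Let $\varpi_1$ be an invariant measure on the level set $1$, and $\varpi_\lambda$ its image under $(v,v')\mapsto(\lambda v,v')$. With a suitable normalization,
$$dv\,dv'=\int_0^\infty\varpi_\lambda\,d\lambda,\qquad\mathfrak m=\int_0^\infty\varpi_\lambda\,dm(\lambda)$$
for a Radon measure $m$ on $(0,\infty)$. We claim that $m([L,2L])\ll L$ for all $L>0$.

Small level sets contain pairs of vectors that are both shorter than $c_0$. So $m$ vanishes near $0$, and we may assume $L=e^{\kappa\ell}\ge1$.

Choose $v_*$ opposite to $v_P$, and small compact neighbourhoods $D_1\ni v_*$ and $D_2\ni v_P$. Since $b_\ell v_P=Lv_P$ and $b_\ell$ has operator norm $O(L)$, we have $|\langle v,v'\rangle|\in[L/C,CL]$ on $D_1\times b_\ell D_2$. The product measure of this set is independent of $L$. So $\varpi_{\lambda_0}(D_1\times b_\ell D_2)\gg1/L$ for some $\lambda_0\in[L/C,CL]$.

With $D_1'=[1/C,2C]D_1$, it follows that $\varpi_\lambda(D_1'\times b_\ell D_2)\gg1/L$ for all $\lambda\in[L,2L]$. Thus
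$$m([L,2L])/L\ll\mathfrak m(D_1'\times b_\ell D_2)\le\|\Theta_{D_1'}\|_\infty\|\Theta_{b_\ell D_2}\|_\infty\ll1,$$
which proves the claim. Finally,
$$\varpi_\lambda(D\times D')\le\frac1\lambda\int_\lambda^{2\lambda}\varpi_{\lambda'}([1,2]D\times D')\,d\lambda' .$$
Integrating against $dm(\lambda)$ and using the claim proves the lemma. ∎

By (5.1), $W_T\cap u_tW_T=\varnothing$ for $|t|\ge1$. Therefore
$$c_{1_{\tilde S_T}}(t)\le\int\Theta_{W_T}\Theta_{u_tW_T}\,d\mu\ll|W_T\cap u_tW_T|+\mathfrak m(W_T\times u_tW_T)\ll T^{-1}1_{|t|<1}+T^{-2}.$$
So $I_T(1_{S_T^+})\ll T^{-2}$ in type I as well. Proposition 2.2 now gives Theorem 2. ∎

## 6. Proof of Theorem 3

**Part (a).** Write $v=ge_1$. Constants may now depend on $v$. If $\Gamma ga_\tau$ diverged as $\tau\to+\infty$, the horocycle through $\Gamma g$ would be closed and $\Gamma v$ would be discrete. So there are arbitrarily large $\tau$, and $\gamma_\tau\in\Gamma$, such that $h=\gamma_\tau ga_\tau$ lies in a fixed compact set. Put $R=e^{\tau/2}$. Then
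$$a_\tau=\operatorname{diag}(R,R^{-1}),\qquad\|\gamma_\tau\|\ll R,\qquad\gamma_\tau v=R^{-1}he_1 .$$

*Producing orbit points.* By equidistribution of expanding horocycle arcs, there is a fixed compact $\Omega\subset G$ such that, for large $\tau$, we have $\Gamma hu_{-t}a_{-\tau}\in\Gamma\Omega$ for at least half of the $t\in[0,1]$. Let $\mathcal S$ be the set of $\gamma\in\Gamma$ admitting a representation
$$\gamma h=b_\gamma a_\tau u_{t_\gamma},\qquad b_\gamma\in\Omega,\quad t_\gamma\in[0,1].$$
Fix one representation for each $\gamma$. The identity $a_\tau u_ta_{-\tau}=u_{R^2t}$ has two consequences.

- Each $\gamma$ accounts for a set of $t$ of diameter $O(R^{-2})$. So $\#\mathcal S\gg R^2$.
- If $|t_\gamma-t_{\gamma'}|\le R^{-2}$, then $\gamma\gamma'^{-1}$ is bounded. So an interval of length $l$ contains $t_\gamma$ for only $O(1+R^2l)$ elements $\gamma$.

For $\gamma\in\mathcal S$, the orbit point $p_\gamma=\gamma\gamma_\tau v=b_\gamma e_1$ is bounded, and $\|\gamma\gamma_\tau\|\ll R^2$.

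*Counting close pairs.* We claim that
$$\#\{(\gamma,\gamma')\in\mathcal S^2:|p_\gamma-p_{\gamma'}|\le2/R\}\ll R^2.\tag{6.1}$$
For such a pair, $b_\gamma^{-1}b_{\gamma'}$ is bounded and has first column $e_1+O(1/R)$. Hence
$$\delta:=h^{-1}\gamma^{-1}\gamma'h=u_{-t_\gamma}\begin{pmatrix}1+O(R^{-1})&O(R^{-2})\\ q&O(1)\end{pmatrix}u_{t_{\gamma'}},\qquad q=O(R).$$
It follows that
$$\delta_{21}=q,\qquad\|\delta\|\ll1+|q|,\qquad\delta_{11}+t_\gamma q=1+O(1/R).$$

The pair is determined by $(\gamma,\delta)$. For $L\ge1$, the lattice $h^{-1}\Gamma h$ has $O(L^2)$ elements of norm $O(L)$. The $O(1)$ elements $\delta$ with $|q|\le1$ contribute $O(R^2)$ pairs.

If $|q|\asymp L$, with $1\le L\ll R$, then $\delta$ confines $t_\gamma$ to an interval of length $O(1/(RL))$. This leaves $O(R/L)$ choices of $\gamma$. Summing $L^2\cdot R/L$ over dyadic $L\ll R$ proves (6.1).

*Conclusion.* By (6.1) and Cauchy–Schwarz, the discs of radius $1/R$ about the points $p_\gamma$ cover area $\gg1$. They lie in a fixed bounded region. Along a sequence $\tau\to\infty$, a set of $w$ of positive measure is therefore covered infinitely often. Each such $w\notin\Gamma v$ satisfies
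$$\liminf_{\|\gamma\|\to\infty}\|\gamma\|^{1/2}|\gamma v-w|<\infty.$$
This condition on $w$ is $\Gamma$-invariant, and $\Gamma$ acts ergodically on $\mathbb R^2$. So it holds almost everywhere. The matching bound $\mu_\Gamma(v,w)\le1/2$ is [LN2, Theorem 4].

**Part (b).** We use the usual duality [GGN, K2]. Write $v=ge_1$ and $w=g'e_1$. If $\gamma gu_t\in g'B_r$, then $|\gamma v-w|\ll r$ and $\|\gamma\|\asymp_g1+|t|$. Conversely, if $|\gamma v-w|<r$ with $r$ small, then $\gamma gu_t\in g'B_{O(r)}$ for some $t\in\mathbb R$.

Convergence of $\int\psi^2$ is unaffected when $\psi(t)$ is replaced by $C_1\psi(C_2t)$. So (b) follows from Theorem 1(a) and (c), with $k=3$ and $y=\Gamma g'$, applied to $u_t$ and to $u_{-t}$. ∎
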